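# Compact Rozansky–Witten models as fully extended TQFTs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Rozansky–Witten model of every compact holomorphic symplectic manifold extends to the point in dimension three. We define a symmetric monoidal $(\infty,3)$-category $\mathcal{RW}$ by completing a 3-category of holomorphic matrix factorisations under gluing along open subsets. The affine models on the Darboux charts of a compact target $X$ glue to an object $[X]\in\mathcal{RW}$, and we prove that this object is fully dualisable. The resulting framed TQFT assigns the 2-periodic B-model on $X$ to the circle, and the state spaces predicted by Rozansky and Witten to closed surfaces. The target need not be projective or Kähler.

## 1 Introduction and summary

The two introductions below can be read independently.

### 1.1 Introduction for physicists

Rozansky–Witten models [RW] are twisted 3-dimensional $\mathcal N=4$ sigma models with a holomorphic symplectic target $X$. For $X=T^*\mathbb C^n$ the theory is free. Its surface defects are Landau–Ginzburg models coupled to the bulk, and its line defects are matrix factorisations [KRS, KR]. Brunner, Carqueville and Roggenkamp [BCR] used these defects to extend the free models to the point. Since the state spaces are infinite-dimensional, they had to discard the third dimension. They expected that for compact $X$ no truncation is necessary. We confirm this expectation.

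The model has no instantons, so it should be assembled from free theories on Darboux charts. A change of chart is implemented by an invertible interface whose superpotential is a generating function. Triple overlaps require junction lines, and quadruple overlaps require junction points. An infinite tower of consistency conditions follows, each of which could be anomalous.

The lowest anomalies vanish for topological reasons, and the others by dimensional analysis. The $k$-th one would need $2k+4$ interaction vertices, each of dimension at least one, while its total dimension must be $2k$. Once the theory is glued, Serre duality on $X$ provides the last adjoint needed to extend it to 3-manifolds.

### 1.2 Introduction for mathematicians

By the cobordism hypothesis [Lu], a fully extended framed 3-dimensional TQFT is the same as a fully dualisable object of a symmetric monoidal 3-category. Kapustin, Rozansky and Saulina [KRS, KR] proposed that holomorphic symplectic manifolds are objects of such a 3-category, built locally from matrix factorisations. The expectation recorded in [BCR] is that the compact ones are fully dualisable.

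In Section 2 we define a symmetric monoidal 3-category $\mathcal{RW}$, independent of any target manifold. Its basic objects are the affine models, with holomorphic potentials as 1-morphisms and matrix factorisations as 2-morphisms. Its general objects are glued from finitely many open pieces of affine ones.

**Theorem.** Let $X$ be a compact complex manifold of dimension $2n$ with a closed non-degenerate holomorphic 2-form $\omega$. The affine models on a finite Darboux cover of $X$ glue to an object $[X]\in\mathcal{RW}$ with the following properties.

1. $[X]$ is fully dualisable.
2. Its value on the circle is the 2-periodic B-model on $X$. The disc gives $\mathcal O_X$ and the pair-of-pants gives the tensor product. In particular the 2-periodic derived category of coherent sheaves is a full subcategory of $\operatorname{End}(1_{[X]})$.
3. Its value on a closed surface of genus $g$ is the finite-dimensional super vector space $H^\bullet\big(X,(\Lambda^\bullet T_X)^{\otimes g}\big)$.

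The framings in (2) and (3) are specified in Sections 2.4 and 3.4. The cobordism hypothesis is not used in the proof. It only serves to restate the theorem as the existence of a symmetric monoidal functor $\mathcal Z_X\colon \mathrm{Bord}^{\mathrm{fr}}_3\to\mathcal{RW}$.

Earlier work falls into three groups.

- **Compact targets.** Roberts and Willerton [RoW] constructed the ribbon category of line operators. A programme for a once-extended TQFT is outlined in [Ro]; see also [Sa, Ba] and the conjectures in [Ne].
- **Affine and cotangent targets.** The truncated theories are constructed in [BCR, BCFR]. Ben-Zvi and Nadler [BZN] and Yiu [Y] give models of the boundary 2-category of a cotangent bundle. Line operators of linear targets are studied in [SV].
- **General targets.** Riva [Ri] builds a commutative approximation to the 3-category, with quasi-coherent sheaves in place of matrix factorisations. Hennion, Holstein and Robalo [HHR] glue matrix factorisation categories up to isotopy.

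To our knowledge, full dualisability in dimension three has not been established for any Rozansky–Witten model with a target of positive dimension. For Reshetikhin–Turaev theories the corresponding problem is solved in [FST].

Several ideas are borrowed. Gluing over Darboux charts is proposed in [KR], and follows the pattern of quantised contact transformations [Ka, PS]. Potentials are identified up to constants as in [Y]. Our vanishing lemma is a weight argument of Gelfand–Fuks type, as in Kontsevich's approach to Rozansky–Witten invariants [Ko].

We do not prove that $[X]$ is independent of the choices made in the gluing. Nor do we classify 1-morphisms by Lagrangian correspondences, or compare $\mathcal Z_X(M)$ for general $M$ with the perturbative invariants of [RW].

## 2 A 3-category of Rozansky–Witten models

Throughout, a category is an $\infty$-category and an $n$-category is an $(\infty,n)$-category. We enlarge the universe when necessary. Horizontal composition, including whiskering, is written $\circ$, and vertical composition is written $\cdot$. Left and right adjoints of $f$ are $f^L$ and $f^R$.

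### 2.1 Definition of the ambient 3-category

**Holomorphic functions.** The completed tensor product is exact on the exact category $\mathrm{NF}$ of nuclear Fréchet spaces. Hence $\mathcal V:=\operatorname{Ind}D^b(\mathrm{NF})$ is a presentably symmetric monoidal stable category. By the open mapping theorem, a map of bounded complexes in $\mathrm{NF}$ is invertible in $\mathcal V$ as soon as it is a quasi-isomorphism of vector spaces.

For Stein manifolds we have $\mathcal O(S)\otimes\mathcal O(S')=\mathcal O(S\times S')$. A *domain* is a Stein open subset $N$ of some $\mathbb C^d$, with coordinates $z$. By Cartan's Theorem B, the Koszul complex of $z-z'$ on $N\times N$ resolves $\mathcal O(N)$. Thus $\mathcal O(N)$ is idempotent over $\mathbb C[z]$, and tensor products over $\mathcal O(N)$ are Koszul complexes (cf. [Ta]). In particular, transversal fibre products of Stein manifolds over domains are computed correctly in $\mathcal V$. Augmented Čech complexes of finite Stein covers of Stein manifolds are also exact in $\mathcal V$.

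Fix a domain $B$. The main case is a point, but families are needed in Section 3.2. Products and derivatives are taken relative to $B$. An *affine* $S$ is an object of the opposite of the category of commutative $\mathcal O(B)$-algebras in $\mathcal V$. We put $D(S)=\operatorname{Mod}_{\mathcal O(S)}(\mathcal V)$. Extension and restriction of scalars make $D$ a lax symmetric monoidal functor on spans of affines [GR, Ma]. We regard it as taking values in the category $\mathcal W$ of idempotent complete stable categories and exact functors.

**Spans with potentials.** Let $\mathcal S$ be the following symmetric monoidal 2-category.

- Objects are affines.
- A 1-morphism $Y\to Y'$ is a pair $(N,W)$, where $N$ is an affine over $Y\times Y'$ and $W\colon N\to\mathbb G_a$.
- 2-morphisms are spans over $Y\times Y'\times\mathbb G_a$.

Composition is by fibre product and addition of potentials. This is a sub-2-category of Haugseng's iterated spans over the classifying stack of $\mathbb G_a$ [Ha]. Objects are self-dual, and a 1-morphism has the reversed span with potential $-W$ as its two-sided adjoint.

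**Matrix factorisations.** Put $\mathcal P=\operatorname{End}_{\mathcal S}(1)$. The functor $(N,W)\mapsto W^{-1}(0)$ from $\mathcal P$ to spans of affines is right adjoint to $S\mapsto(S,0)$, so it is lax symmetric monoidal. So is its composite with $D$. In the value of this composite at $(B,0)$, the unit has endomorphism ring $\mathcal O(B)[u]$, with $u$ of cohomological degree 2. Define

$$\operatorname{MF}(N,W):=\bigoplus_{\lambda\in\mathcal O(B)}D\big((W-\lambda)^{-1}(0)\big)[u^{-1}].\tag{2.1}$$

Here $u$ is inverted on morphism complexes, and the result is idempotent completed. The sum is Day convolution with the commutative algebra $\bigoplus_\lambda (B,\lambda)$, so $\operatorname{MF}$ is again lax symmetric monoidal.

Let $N$ be Stein. Consider modules over the Koszul algebra $\mathcal O(N)[\epsilon]$, $d\epsilon=W$, which are bounded complexes of finite free $\mathcal O(N)$-modules. Their morphism complexes are $(\operatorname{Hom}_{\mathcal O(N)}(E,E')[u],\,[d+u\epsilon,-])$. After inverting $u$ these are the morphism complexes of the matrix factorisations $d+\epsilon$ (cf. [Pr]). So $\operatorname{MF}(N,W)$ contains the usual finite-rank matrix factorisations as a full subcategory.

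**Completion.** Let $\mathbb P$ be the symmetric monoidal category of cocomplete $\mathcal W$-modules. Its objects are in particular 2-categories with stable, idempotent complete Hom categories. Using the duality $(N,W)\mapsto(N,-W)$, view $\operatorname{MF}$ as a commutative algebra in $\operatorname{Fun}(\mathcal P^{\mathrm{op}},\mathcal W)$. Let $\mathcal B$ be its category of modules. We now perform three steps.

1. Replace each $\mathcal S(Y,Y')$ by $\operatorname{Fun}(\mathcal S(Y,Y')^{\mathrm{op}},\mathcal W)\in\mathbb P$.
2. Pass to $\mathbb P$-enriched presheaves, with Day convolution [Hi].
3. Extend scalars along the map from $\operatorname{End}(1)=\operatorname{Fun}(\mathcal P^{\mathrm{op}},\mathcal W)$ to $\mathcal B$.

The result is a closed symmetric monoidal 3-category $\widehat{\mathcal{RW}}_B$. It has limits and colimits, satisfies $\operatorname{End}(1)=\mathcal B$, and receives a symmetric monoidal functor from $\mathcal S$. For $f=(N,W)$ and $f'=(N',W')$ from $Y$ to $Y'$ we have

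$$\operatorname{Hom}(f,f')=\operatorname{MF}(N\times_{Y\times Y'}N',\,W'-W).\tag{2.2}$$

Indeed, the functor $P\mapsto P\otimes f'$ from $\mathcal P$ to $\mathcal S(Y,Y')$ has the left adjoint $f\mapsto(N\times_{Y\times Y'}N',W-W')$. The same argument shows that the internal Hom $\underline{\operatorname{Hom}}(f,f')\in\mathcal B$ is $(N\times_{Y\times Y'}N',W'-W)$. A span acts as the pushforward of the structure sheaf of its apex.

The construction is functorial in $B$ and in automorphisms of $\mathbb G_a$. Thus $\mu\in\mathcal O(B)^\times$ acts by $(N,W)\mapsto(N,\mu W)$, and it multiplies $u$ by $\mu^{\pm1}$.

We can repeat the construction with the trivial group in place of $\mathbb G_a$ and with $D$ in place of $\operatorname{MF}$. This gives the *theory without potentials*, which maps to $\widehat{\mathcal{RW}}_B$. Its 2-morphisms between spans are bimodules.

### 2.2 Locality and Knörrer periodicity

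A map $i\colon S\to N$ gives two 2-morphisms $i_*\colon(S,i^*W)\to(N,W)$ and $i^*\colon(N,W)\to(S,i^*W)$.

**Lemma 2.1.** We have $i^*\dashv i_*$. If $S$ is the derived zero locus of $r$ functions on $N$, then also $i_*\dashv i^*[-r]$.

*Proof.* In the theory without potentials over $N$, these are extension and restriction of scalars. There both adjunctions are standard and $\mathcal O(N)$-linear. Now compose with $(N,W)\colon N\to Y\times Y'$ and use the self-duality of $Y$. ∎

A morphism $l$ in a 2-category is a *localisation* if it has a right adjoint with invertible counit. Then $l^Rl$ is an idempotent algebra. Idempotents split in $\widehat{\mathcal{RW}}_B$ and in its Hom 2-categories. So every idempotent algebra $A\in\operatorname{End}(f)$ comes from a unique localisation $f\to f_A$.

Let $Y=B\times\mathbb C^n$ and $Y'=B\times\mathbb C^{n'}$. We call $f=(N,W)\colon Y\to Y'$ a *Landau–Ginzburg 1-morphism* if $N$ is a Stein open subset of $Y\times Y'\times\mathbb C^r$. The last coordinates $a_1,\dots,a_r$ are the *auxiliary variables*. Put $C_f=\{\partial_aW=0\}$. Let $\gamma_f\in\operatorname{End}(f)$ be the span whose apex is the derived zero locus of $\partial_aW$.

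**Lemma 2.2.** The 2-morphism $\gamma_f$ is a finite sum of shifts of $1_f$, and $1_f$ is one of the summands. Restriction to a Stein open $N_1\subset N$ is a localisation of $f$. It depends only on $N_1\cap C_f$, and it is invertible if $N_1\supset C_f$.

*Proof.* The identity $1_f$ is the Koszul matrix factorisation of $W(a')-W(a)$. Differentiating $d^2=W(a')-W(a)$ with respect to $a'_i$ shows that $\partial_{a_i}W$ acts on it by zero. Since $\gamma_f$ is the composite of the cones of these endomorphisms, the first claim follows.

Restriction is a localisation by Lemma 2.1, because $N_1\times_NN_1=N_1$. Let $N_1\subset N_2$ have the same intersection with $C_f$. The homology sheaves of the Koszul complex of $\partial_aW$ are coherent and supported on $C_f$. By Theorem B, the map between the two idempotent algebras becomes invertible after composing with $\gamma_f$. Hence it is invertible. Two arbitrary Stein opens are compared through their intersection. ∎

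**Lemma 2.3.**

1. Between 1-morphisms from $1$ to $\mathbb C_s$, the span $\theta\colon(\{0\},0)\to(\mathbb C^2_{s,p},sp)$ with apex $\{s=0\}$ is a localisation.
2. The span with apex $\{s=0\}$ is an isomorphism $(N,W)\to(N\times\mathbb C^2,W+sp)$. Its inverse is the span with apex $\{p=0\}$.

*Proof.* Write $\theta=i_*\cdot\pi^*$ with $\pi\colon\mathbb C_p\to\{0\}$ and $i\colon\mathbb C_p\to\mathbb C^2$. Then $\theta^R=\pi_*\cdot i^*[-1]$. On $Z=\{s(p-p')=0\}$, the composite $\theta\cdot\theta^R$ is $\mathcal O_{s=0}[-1]$ and the identity is $\mathcal O_{p=p'}$. In the exact sequence

$$0\to\mathcal O_{s=0}\xrightarrow{\,p-p'\,}\mathcal O_Z\to\mathcal O_{p=p'}\to0$$

the middle term is a contractible matrix factorisation. So $\theta\cdot\theta^R\cong1[-2]\cong1$. Any such isomorphism forces the counit to be invertible [J, A1.1.1], which proves (1).

Now forget the map to $\mathbb C_s$. Then $\theta$ still has a right inverse. The span $\{p=0\}$ is a left inverse, because the two lines meet transversally in a point. Tensoring with $(N,W)$ gives (2). ∎

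### 2.3 Open pieces

For an object $x$, let $\mathcal L(x):=\operatorname{End}(1_x)$ be its braided category of line operators. Let $A\in\mathcal L(x)$ be an idempotent algebra, and put $e_A=(1_x)_A$. For each $h\colon y\to x$ we have $e_A\circ h=h_{A\circ h}$. Hence the localisation $1_x\to e_A$ makes $e_A$ an idempotent algebra in $\operatorname{End}(x)$, and its right adjoint makes $e_A$ an idempotent coalgebra.

Splitting $e_A$ gives the *open piece* $x_A$, together with $j\colon x_A\to x$ and $j^*\colon x\to x_A$ such that

$$j^*\dashv j\dashv j^*,\qquad j^*\circ j=1,\qquad j\circ j^*=e_A .$$

The 1-morphisms $y\to x_A$ are the $h\colon y\to x$ for which $1_h\to A\circ h$ is invertible.

Finitely many idempotent algebras $A_i$ *cover* $x$ if the unit of $\mathcal L(x)$ is $\lim_IA_I$. Here $I$ runs over non-empty sets of indices and $A_I=\prod_{i\in I}A_i$. We write $e_I$ and $x_I$ accordingly. Covers of a 1-morphism by commuting idempotent algebras are defined in the same way.

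For a cover we have $1_x=\operatorname{colim}_Ie_I$. Indeed, $\operatorname{colim}_Ie_I\circ h\to h$ is invertible for each $h=e_J$, and hence for $h=1_x$ by Lemma A.1. Thus Lemma A.1 applies to covers of objects as well as to covers of 1-morphisms.

**Definition 2.4.** $\mathcal{RW}_B\subset\widehat{\mathcal{RW}}_B$ is the full sub-3-category of objects that have a finite cover whose members are equivalent to open pieces of affines. We write $\mathcal{RW}$ when $B$ is a point.

This subcategory is closed under tensor products. By Lemma A.1, its Hom categories are finite limits of retracts of presentable categories, and so they are presentable.

### 2.4 Dualisability

**Proposition 2.5.** Every $x\in\mathcal{RW}_B$ is dualisable in $\mathcal{RW}_B$, and $\operatorname{ev}_x\colon x\otimes x^\vee\to1$ has a left adjoint.

*Proof.* This holds for affines, because it holds in $\mathcal S$. It passes to open pieces: the dual of $x_A$ is $(x^\vee)_{A^\vee}$, and $\operatorname{ev}_{x_A}=\operatorname{ev}_x\circ(j\otimes j)$ has the left adjoint $(j^*\otimes j^*)\circ\operatorname{ev}_x^L$.

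Let $x$ be covered by such pieces. The map of internal Homs $y\otimes[x,1]\to[x,y]$ is natural in $x$ and invertible for each $x_I$. By Lemma A.1 it is invertible for $x$. So $x$ is dualisable, and its dual is covered by the $x_i^\vee$.

The 1-morphism $\operatorname{ev}=\operatorname{ev}_x$ is covered by the localisations

$$\operatorname{ev}\circ(e_I\otimes1)\cong\operatorname{ev}_{x_I}\circ(j^*\otimes j^*),$$

all of which have left adjoints. Right Kan extensions exist by presentability. The map $\operatorname{ev}\circ\operatorname{Ran}_f(1)\to\operatorname{Ran}_f(\operatorname{ev})$ is natural in $f\colon x\otimes x^\vee\to1$, and it is invertible whenever $f$ has a left adjoint. By Lemma A.1 it is invertible for $f=\operatorname{ev}$. This says that $\operatorname{Ran}_{\operatorname{ev}}(1)$ is left adjoint to $\operatorname{ev}$. ∎

We call the unit and counit of this adjunction the *cup* and the *saddle*:

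$$\iota\colon1\to\mathsf H(x):=\operatorname{ev}\circ\operatorname{ev}^L,\qquad \sigma\colon\operatorname{ev}^L\circ\operatorname{ev}\to1_{x\otimes x^\vee}.$$

The object $\mathsf H(x)\in\mathcal B$ is the value of $x$ on the circle with the framing that bounds a disc. It is an algebra with unit $\iota$, and its multiplication is the pair-of-pants $m=\operatorname{ev}\circ\,\sigma\circ\operatorname{ev}^L$. By adjunction it is the internal endomorphism algebra $\underline{\operatorname{End}}(1_x)$. In particular $\operatorname{Hom}(1,\mathsf H(x))=\mathcal L(x)$.

Restriction to an open piece induces an algebra map $\mathsf H(x)\to\mathsf H(x_A)$, which is the localisation at $A$. The saddle of $x_A$ is $(j^*\otimes j^*)\circ\sigma\circ(j\otimes j)$. These constructions are determined by universal properties, so they are functorial in $(x,A)$. They commute with change of $B$.

Call a 2-morphism *good* if it lies in a doubly infinite chain of adjoints. Good 2-morphisms are closed under both compositions and under tensor products.

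**Lemma 2.6.** If $\iota$ and $\sigma$ are good, then $x$ is fully dualisable.

*Proof.* Call a 1-morphism good if it lies in a doubly infinite chain of adjunctions with good units and counits. The good 1- and 2-morphisms, between the objects with good evaluation and coevaluation, form a symmetric monoidal sub-3-category with duals.

Taking right adjoints in the zigzag identities shows that $\sigma^R$ and $\iota^R$ exhibit $\operatorname{ev}\dashv\operatorname{ev}^L$ (cf. [Lu, Rem. 3.4.22]). Hence $\operatorname{ev}$ is good. Up to the braiding, the coevaluation is the image of $\operatorname{ev}$ under the duality anti-equivalence, so it is good too. ∎

### 2.5 Darboux charts

Let $Y=B\times\mathbb C^n$ with coordinates $q$, and consider

$$e=\big(Y\times Y\times\mathbb C^n_p,\ p\cdot(q'-q)\big)\colon Y\to Y .$$

This is the holomorphic version of the unit 1-morphism of [BCR]. Pulling back the $n$-th tensor power of Lemma 2.3(1) along $q'-q$ gives a localisation $1_Y\to e$.

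For a Stein open $U\subset B\times\mathbb C^{2n}$, let $e_U$ be the restriction of $e$ to $\{(q,p)\in U\}$. By Lemma 2.2 we may equally use $(q',p)\in U$. Let $A_U\in\mathcal L(Y)$ be the idempotent algebra of $1_Y\to e_U$. The *affine Rozansky–Witten model with target $U$* is the open piece

$$[U]:=Y_{A_U}.$$

We have $A_UA_V=A_{U\cap V}$ and $A_\varnothing=0$. Finite Stein covers of $U$ give covers of $[U]$.

Let $f=(N,W)$, and let $\nu\colon N\to V$ be a map over $B$. The span $V\times N\xleftarrow{(\nu,1)}N\xrightarrow{1}N$ is a 2-morphism

$$\mathrm{act}_\nu\colon(V,0)\otimes f\to f .$$

It is an action of the algebra $(V,0)\in\mathcal B$, whose unit is $\pi^*$ for $\pi\colon V\to B$ and whose multiplication is $\Delta^*$.

**Lemma 2.7.** The action on $e_U$ defined by $\nu=(q,p)$ induces an equivalence of algebras $\alpha_U\colon(U,0)\to\mathsf H([U])$. It carries $\mathcal O(V)$ to $A_V$ for $V\subset U$. In particular, the endomorphism ring of the unit of $\mathcal L([U])$ has homotopy groups $\mathcal O(U)[u^{\pm1}]$.

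*Proof.* Since $1_Y\to e_U$ is the localisation at the central idempotent $A_U$, we have

$$\mathsf H([U])=\underline{\operatorname{End}}(e_U)=\underline{\operatorname{Hom}}(1_Y,e_U).$$

By (2.2) this is the restriction of $e_U$ to $q=q'$, namely $(U,0)$. Under this identification $\alpha_U$ is the identity span. The identification is compatible with shrinking $U$. Finally, the unit of $\mathcal L([U])$ corresponds to $\mathcal O(U)\in\operatorname{MF}(U,0)$. ∎

## 3 Fully extended framed TQFTs

From now on $n\geq1$. For $n=0$ the theorem is trivial.

### 3.1 Canonical transformations

Let $\phi\colon U\to U'$ be a fibrewise symplectomorphism between Stein open subsets of $B\times\mathbb C^{2n}$. A *phase function* for $\phi$ is a Landau–Ginzburg 1-morphism $f=(N,W)\colon Y\to Y$ with three properties.

- The number $r$ of auxiliary variables satisfies $r\equiv n \pmod 2$.
- The functions $\partial_{a_i}W$ have independent differentials along $C_f$.
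- The map $(q,-\partial_qW;\,q',\partial_{q'}W)$ sends $C_f$ isomorphically onto the graph of $\phi$.

For example, $e_U$ is a phase function for the identity of $U$. Composites of phase functions are phase functions. So are their base changes and rescalings.

**Lemma 3.1.** A phase function $f$ defines a 1-morphism $[U]\to[U']$. It satisfies $f\circ A_V=A_{\phi(V)}\circ f$ for all Stein opens $V\subset U$.

*Proof.* The composite $f\circ e$ has potential $W(q,a,q')+p\cdot(q-q_0)$. The localisation $f\to f\circ e$ is the span with apex $\{q=q_0\}$.

Let $N''$ be the domain of those $(q_0,q,a,q')$ for which both $(q,a,q')$ and $(q_0,a,q')$ lie in $N$. By Theorem B we can write $W(q,a,q')-W(q_0,a,q')=g\cdot(q-q_0)$ on $N''$. Setting $p=-g$ makes $N''$ a span from $f\circ e$ to $f$. It meets $\{q=q_0\}$ transversally in $N$, so it is a left inverse of the localisation. Thus $f\cong f\circ e$.

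On the critical locus of $f\circ e$ we have $q=q_0$ and $p=-\partial_qW$. By Lemma 2.2, $f\circ A_V$ is therefore the idempotent of the open set $\{(q,-\partial_qW)\in V\}\subset N$. Symmetrically, $A_{V'}\circ f$ is the idempotent of $\{(q',\partial_{q'}W)\in V'\}$. For $V'=\phi(V)$ these sets have the same intersection with $C_f$. For $V=U$ they contain $C_f$. ∎

In the rest of this subsection we work with germs at a point of $U$, so we allow $U$ and $B$ to shrink.

Let $f,f'$ be phase functions for the same $\phi$, and identify $C_f=C_{f'}=:C$. On $C$, both potentials are fibrewise primitives of $p'dq'-p\,dq$. So they differ by some $\lambda\in\mathcal O(B)$. The span $N\leftarrow C\to N'$ thus defines a 2-morphism $\gamma_{f,f'}$ in the summand $\lambda$ of (2.1).

Call a 2-morphism $f\to f'$ *coherent* if it lies in the thick subcategory generated by $\gamma_{f,f'}$. A *coherent isomorphism* is a coherent 2-morphism with a coherent inverse. By Lemma 2.2, the coherent endomorphisms of $f$ form the thick subcategory generated by $1_f$.

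**Lemma 3.2.**

1. Coherent 2-morphisms are closed under vertical and horizontal composition.
2. Every germ $\phi$ has a phase function, and any two are coherently isomorphic.
3. The germ of a phase function is an equivalence $[U]\to[U']$.
4. The only coherent automorphisms of a phase function $f$ are $1_f$ and $1_f[1]$.

*Proof.* We use the following observation. Suppose the apex of a span $f\to f'$ is the derived zero locus of functions on a Stein manifold. Suppose these functions generate the ideal of a submanifold which the span identifies with $C$ on both sides. Then the span is coherent. Indeed, the truncations of the Koszul complex filter it by dg ideals, with subquotients that are sums of shifts of $\mathcal O(C)$. Moreover, by Lemma 2.2 we may compose with $\gamma_f$ or $\gamma_{f'}$ before testing coherence.

(1) It suffices to compose generators. The vertical composite $\gamma_{f',f''}\cdot\gamma_{f,f'}$ has apex $C\times_{N'}C$, to which the observation applies. The horizontal composite $\gamma_{g,g'}\circ\gamma_{f,f'}$ has as its apex the manifold $C_g\times_YC_f$. On it, the critical equations of $g\circ f$ generate the ideal of $C_{g\circ f}$. So the observation applies after composing with $\gamma_{g\circ f}$.

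(2) By the observation and Lemmas 2.2 and 2.3, each of the following moves is a coherent isomorphism:

- shrinking $N$ around $C_f$;
- a biholomorphic change of auxiliary variables;
- adding a term $sp$ in two new auxiliary variables;
- adding a function on $B$.

That these moves suffice is Hörmander's theorem [Hö]. We recall the argument, to show that it works over $B$.

Write $y=(q,q')$. Choose a quadratic form $Q(y)$ such that the Lagrangian of $W+Q$ projects isomorphically to the covector coordinates $\xi$. Adding hyperbolic terms and changing variables turns $W+Q$ into

$$W(y',a)+Q(y')+\xi\cdot(y-y').$$

This function is Morse in $(y',a)$. By the Morse lemma with parameters, it is equivalent to $S(\xi)+\xi\cdot y+\sum z_i^2$. The Lagrangian determines $S$ up to a function on $B$. The parity condition determines the number of squares modulo 2, and a sum of two squares is hyperbolic. This proves uniqueness. The same normal form, with $Q$ subtracted, proves existence.

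(3) Let $\bar f$ be a phase function for $\phi^{-1}$. By (2), $\bar f\circ f\cong e_U$ and $f\circ\bar f\cong e_{U'}$.

(4) We use the residue field argument of [BR]. Let $E$ be the stalk of the endomorphism ring of the unit of $\mathcal L([U])$. By Lemma 2.7, $\pi_*E=\mathcal O_z[u^{\pm1}]$. By (3), coherent automorphisms of $f$ correspond to invertible perfect $E$-modules $M$.

Let $k=\bigotimes_iE/z_i$ for local coordinates $z_i$ on $U$, so that $\pi_*k=\mathbb C[u^{\pm1}]$. Each $z_i$ acts as zero on $E/z_i$, because $\pi_1(E/z_i)=0$. Hence every homotopy class of $k\otimes M$ extends to a map from a shift of $k$. So $k\otimes M$ is a finite sum of shifts of $k$. Since $M$ is invertible, there is exactly one summand. By Nakayama's lemma, $M$ is a shift of $E$. ∎

**Lemma 3.3.** Locally, the equivalence $\mathsf H([U])\to\mathsf H([U'])$ induced by a phase function carries $\alpha_U$ to $\alpha_{U'}\cdot\phi_*$, compatibly with units.

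*Proof.* Identify $U'$ with $U$ by $\phi$. We must show that the canonical isomorphism $\theta\colon f\circ e_U\to e_{U'}\circ f$ intertwines the two actions of $(U,0)$. These are $\mathrm{act}_\nu$ and $\mathrm{act}_{\nu'}$, for maps $\nu,\nu'$ that agree on the critical locus $C$.

By (2.2), $\theta$ is a 2-morphism $1\to(P,F)$, where $P$ is the fibre product of the two total spaces and $F$ is the difference of the potentials. The two composites to be compared arise from $\theta$ by applying $\mathrm{act}_\nu$ and $\mathrm{act}_{\nu'}$ on $(P,F)$. So it suffices to show that the action $\mathrm{act}_\nu$ on $(P,F)$ depends only on $\nu|_C$.

The critical scheme of $F$ is the self-intersection of the graph of $\phi$, so it is the manifold $C$. Its codimension is even by the parity condition. By the Morse–Bott lemma and Lemma 2.2, we may assume that $P$ is a neighbourhood of $C$ in $C\times\mathbb C^{2k}$ and that $F=\sum s_ip_i$.

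Now conjugate $\mathrm{act}_\nu$ by the mutually inverse spans $\{s=0\}$ and $\{p=0\}$ of Lemma 2.3. They meet transversally in $C$, so the result is $\mathrm{act}_{\nu|_C}$ on $(C,0)$. This identification respects units. ∎

### 3.2 Gluing

We solve the gluing problem universally, for all families of Darboux charts at once.

Let $\mathcal D$ be the following site. An object $(B,U)$ consists of a domain $B$ and a fibrewise symplectic submersion $U\to B$ which is isomorphic to a Stein open subset of $B\times\mathbb C^{2n}$. A morphism $(B',U')\to(B,U)$ consists of

- a holomorphic map $B'\to B$;
- a function $\mu\in\mathcal O(B')^\times$;
- an open embedding $U'\to B'\times_BU$ over $B'$ that multiplies the symplectic form by $\mu$.

Covers are open covers of $U$, where $B$ may also shrink. We write $F^+$ for the hypersheafification of a presheaf $F$ of spaces. Postnikov towers of hypersheaves converge, since this can be checked on the finite-dimensional manifolds $U$.

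Through Jacobians, a representation of the conformal symplectic group $\mathrm{GSp}(2n)$ defines a vector bundle on $\mathcal D$. A representation has *weight* $w$ if the scalar $t$ acts by $t^w$. Thus the vertical tangent bundle $T$ has weight 1, and the conformal factor has weight 2.

A *model* of $(B,U)$ is an object $x\in\mathcal{RW}_B$ together with idempotent algebras $A_V$ on its base changes, one for each $B'\to B$ and each Stein open $V\subset B'\times_BU$. We require that these data be equivalent to those of $[U]$, for some choice of Darboux coordinates.

Rescaling potentials by $\mu$ turns $[U]$ into the model of $\{(q,\mu p):(q,p)\in U\}$. Hence base change, rescaling and passage to open pieces make the spaces of models into a presheaf $\mathcal M$ on $\mathcal D$.

**Proposition 3.4.** $\mathcal M^+$ has a global section which is locally $[U]$, with transition maps locally given by phase functions.

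*Proof.* We first identify the higher homotopy sheaves. An automorphism of $[U]$ fixing all $A_V$ induces $\mathbb C$-algebra automorphisms of the rings $\mathcal O(V)$, compatible with restriction. These are identities, because $h(z)$ is the only number $\lambda$ for which $h-\lambda$ is not invertible near $z$. The automorphism also fixes $u$, which comes from the unit object. By Lemma 2.7 we therefore have canonically

$$\pi_3=\mathcal O^\times,\qquad\pi_{2k+3}=\mathcal O\,u^{-k}\quad(k\geq1).$$

The remaining homotopy sheaves above degree 3 vanish. The line bundle $\mathcal O\,u^{-k}$ has weight $\pm2k$.

By Lemmas 3.1 and 3.2, the objects $[U]$ and the local isomorphism classes of phase functions form a descent datum. This gives a section of $\tau_{\leq1}\mathcal M^+$.

The obstruction to lifting it to $\tau_{\leq2}\mathcal M^+$ lies in $H^3(\mathcal D,\pi_2)$. We compute it on a hypercover, choosing phase functions in degree 1 and coherent isomorphisms in degree 2. The obstruction cocycle is the failure of the tetrahedra to commute. By Lemma 3.2(1) its values are coherent automorphisms. By Lemma 3.2(4) it thus comes from $H^3(\mathcal D,\mathbb Z/2)$.

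The remaining obstructions lie in

$$H^4(\mathcal D,\mathcal O^\times)\quad\text{and}\quad H^{2k+4}(\mathcal D,\mathcal O\,u^{-k}).$$

All three kinds of groups vanish by Lemma A.2, the last because $2k+4>2k$. ∎

We now add an identification of the circle to the gluing data.

Let $\mathcal M_1$ be the presheaf of models $x$ equipped with an equivalence $\alpha\colon(U,0)\to\mathsf H(x)$ and an isomorphism $\alpha\cdot\pi^*\cong\iota$. We require that $\alpha$ carry each $\mathcal O(V)$ to $A_V$. Let $\mathcal M_2$ be the presheaf of such data together with an isomorphism

$$m\cdot(\alpha\otimes\alpha)\cong\alpha\cdot\Delta^*$$

that is compatible with units.

**Proposition 3.5.** The section of Proposition 3.4 lifts to $\mathcal M_2^+$.

*Proof.* For $r=1,2$, let $\mathcal K_r$ be the sheaf of unit-preserving automorphisms of $\Delta^*\colon(U^r,0)\to(U,0)$. It is the fibre of $\operatorname{Aut}(\mathcal O_\Delta)\to\operatorname{Aut}(\mathcal O_U)$, where $\mathcal O_\Delta\in\operatorname{MF}(U^{r+1},0)$.

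The Koszul resolution gives $\operatorname{Ext}^\ell(\mathcal O_\Delta,\mathcal O_\Delta)=\Lambda^\ell(T^{\oplus r})$, and the map to $\operatorname{End}(\mathcal O_U)$ is the projection onto $\ell=0$. So $\pi_j\mathcal K_r$ has a finite filtration with graded pieces

$$\Lambda^\ell(T^{\oplus r})\,u^{-k},\qquad\ell\geq1,\quad2k=\ell+j .$$

For $j=0$ this filtration is central. Each piece has weight at least $\ell-2k=-j$. By Lemma A.2, its cohomology vanishes in degrees greater than $j$.

Consider the fibre of $\mathcal M_1^+$ over the given section. It is a torsor under the sheaf of automorphisms of $(U,0)$ that preserve the unit and the idempotents. By Lemma 3.3, the local sections $\alpha_U$ all lie in one component. This component is a torsor under a connected group whose loop space is $\mathcal K_1$. The obstructions to a global section lie in $H^{j+2}(\mathcal D,\pi_j\mathcal K_1)$, and these groups vanish.

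The fibre of $\mathcal M_2^+$ over the resulting section is locally non-empty, because $\alpha_U$ is an algebra map. It is thus a torsor under $\mathcal K_2$. The obstructions to trivialising it lie in $H^{j+1}$ of the graded pieces of $\pi_j\mathcal K_2$, and these vanish as well. ∎

Now let $X$ be compact and let $B$ be a point. The Stein opens of $X$ that admit Darboux coordinates form a basis closed under intersection. They are objects of $\mathcal D$.

**Proposition 3.6.** There is a finite cover $\{U_i\}$ of $X$ by such opens, and an object $[X]\in\mathcal{RW}$ covered by models of the $U_i$. Moreover,

$$\mathsf H([X])\cong\underline X:=\lim_I\,(U_I,0)\in\mathcal B,\qquad\iota\cong\pi^*,\qquad m\cong\Delta^* .$$

*Proof.* We first pass from the hypersheaf to a finite cover. On the given basis, let $F$ be the fibre of $\mathcal M_2\to\mathcal M_2^+$ over our section. Its stalks are contractible.

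Suppose that for some finite cover we have compatible points of $F(U_I)$ on the $k$-skeleton of the nerve. Each $(k+1)$-face $I$ then gives a $k$-sphere in $F(U_I)$, which is null-homotopic near every point. Shrink the cover so that its new members are relatively compact in the old ones. By compactness, the data extend to the $(k+1)$-skeleton of any sufficiently fine refinement.

Small balls in finitely many fixed Darboux charts give arbitrarily fine covers of bounded multiplicity. So after finitely many steps we obtain a point of $\lim_I\mathcal M_2(U_I)$, for a finite cover by such balls. It consists of a diagram of models $x_I$, with $x_I=0$ if $U_I=\varnothing$, and compatible identifications of their circles.

Put $[X]:=\lim_Ix_I$, with projections $\mathrm{pr}_I$. Then $\mathcal L([X])=\lim_I\operatorname{End}(\mathrm{pr}_I)$. For a Stein open $V\subset X$, the idempotent algebras $A_{V\cap U_I}\circ\mathrm{pr}_I$ are compatible. They define an idempotent algebra $A_V\in\mathcal L([X])$.

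By the universal property of open pieces, $[X]_{A_V}=\lim_I(x_I)_{A_{V\cap U_I}}$. If $V\subset U_i$, all arrows $I\to I\cup\{i\}$ in this diagram are equivalences. The limit is then $(x_i)_{A_V}$.

For any finite Stein cover of $X$, the corresponding $A_V$ cover $[X]$, as one checks in each $\operatorname{End}(\mathrm{pr}_I)$. Hence $[X]\in\mathcal{RW}$. Finally, $\mathsf H([X])=\lim_I\mathsf H(x_I)$ as algebras. The data of $\mathcal M_2$ identify this limit, its unit and its multiplication as claimed. ∎

### 3.3 Full dualisability

We first describe $\underline X$. Let $\mathcal B_0$ be the endomorphism 2-category of the unit in the theory without potentials, and let $\rho\colon\mathcal B_0\to\mathcal B$ be the canonical functor. Form $X_0=\lim_IU_I$ in $\mathcal B_0$.

By base change, the localisations $U_I\to U_I\cap U_i$ induce a localisation $X_0\to U_i$. These localisations cover $X_0$. By Lemma A.1, $\rho(X_0)=\underline X$ and

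$$\operatorname{Hom}(X_0^{\otimes a},X_0^{\otimes b})=\lim D(U_{I_1}\times\dots\times U_{I_{a+b}}).$$

Composition is convolution of kernels, computed by Čech complexes.

The $U_i$ are relatively compact in Stein charts. So bounded complexes with coherent cohomology on $X^{a+b}$ are perfect on each product of $U_I$'s. By Theorem B they form a full subcategory of this limit. Likewise, for such complexes $E,E'$ on $X$ we have

$$\operatorname{Hom}(\rho E,\rho E')=R\operatorname{Hom}_X(E,E')\otimes\mathbb C[u^{\pm1}].$$

This is the sense in which $\underline X$ is the 2-periodic B-model on $X$. Together with Proposition 3.6, it proves part (2) of the main theorem.

**Theorem 3.7.** The object $[X]\in\mathcal{RW}$ is fully dualisable.

*Proof.* By Lemma 2.6, it suffices to show that the cup and the saddle are good.

*The cup.* By Proposition 3.6 the cup is the image under $\rho$ of $\pi^*\colon1\to X_0$. Both $\pi^*$ and $\pi_*$ have kernel $\mathcal O_X$. The maps $\mathbb C\to R\Gamma(X,\mathcal O)$ and $\mathcal O_{X\times X}\to\mathcal O_\Delta$ exhibit $\pi^*\dashv\pi_*$.

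Trivialise the canonical bundle by $\omega^n$. Consider the Gysin map of the diagonal and the Serre trace,

$$\mathcal O_\Delta\to\mathcal O_{X\times X}[2n],\qquad R\Gamma(X,\mathcal O)[2n]\to\mathbb C .$$

The trace is a morphism in $\mathcal V$. Indeed, the Čech complex has finite-dimensional cohomology, and is therefore equivalent to its cohomology in $\mathcal V$.

The two zigzag composites are endomorphisms of $\mathcal O_X$, that is, holomorphic functions. Their value at a point is the trace of the class of that point. This equals 1 in the standard normalisation of Serre duality. So $\pi_*\dashv\pi^*[2n]$, and shifting these two adjunctions gives a doubly infinite chain.

*The saddle.* For $Y=\mathbb C^n$ the saddle is the span

$$Y\times Y\xleftarrow{\ \Delta\ }Y\xrightarrow{\ \Delta\ }Y\times Y .$$

The diagonal is the zero locus of $n$ functions, so this span is good by Lemma 2.1. The saddle of an open piece of $Y$ arises from it by whiskering, so it is good too.

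Put $x=[X]$. Choose a finite Stein cover $\{V_a\}$ so fine that any members with a common point lie in a single $U_i$. We now use multi-indices for this cover. By Lemma A.1,

$$\operatorname{End}(x\otimes x^\vee)=\lim_{I,J,K,L}\operatorname{Hom}(x_I\otimes x_J^\vee,\ x_K\otimes x_L^\vee).$$

Adjunctions are unique when they exist [RV]. Hence a morphism in a limit of 2-categories is good if all of its components are good. The components of the saddle are

$$\sigma_{IJKL}=(j_K^*\otimes j_L^*)\circ\sigma\circ(j_I\otimes j_J).$$

If $V_I\cap V_J\cap V_K\cap V_L\neq\varnothing$, all four sets lie in some $U_i$. Then $\sigma_{IJKL}$ is a whiskering of the saddle of a model of $U_i$, so it is good.

Suppose instead that the intersection is empty. For $A\in\mathcal L(x)$ we have $\operatorname{ev}\circ(A\otimes1)\cong\operatorname{ev}\circ(1\otimes A^\vee)$. Taking mates gives $(A\otimes1)\circ\operatorname{ev}^L\cong(1\otimes A^\vee)\circ\operatorname{ev}^L$. Apply these relations on the source of $\sigma$, and the interchange law on its target. We obtain

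$$(A_K\otimes A_L^\vee)\circ\sigma\circ(A_I\otimes A_J^\vee)\cong\sigma\circ(A_IA_JA_KA_L\otimes1)=0 .$$

Hence $\sigma_{IJKL}=0$. A zero 2-morphism has the zero 2-morphism as its adjoint on both sides, so it is good. ∎

### 3.4 Partition functions and state spaces

By the cobordism hypothesis, Theorem 3.7 gives a symmetric monoidal functor

$$\mathcal Z_X\colon\mathrm{Bord}_3^{\mathrm{fr}}\to\mathcal{RW},\qquad\mathcal Z_X(+)=[X].$$

Closed framed 3-manifolds are sent to $\pi_0\,\mathbb C[u^{\pm1}]=\mathbb C$.

Decompose a closed surface $\Sigma_g$ of genus $g$ into a disc, $g$ handles and a second disc. Frame it so that the reflected disc and pair-of-pants are the right adjoints of $\iota$ and $m$. Then

$$\mathcal Z_X(\Sigma_g)=\iota^R\cdot(m\cdot m^R)^g\cdot\iota .$$

The right-hand side is defined without the cobordism hypothesis.

**Proposition 3.8.** $\mathcal Z_X(\Sigma_g)$ is the finite-dimensional super vector space

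$$\bigoplus_{i,\ell_1,\dots,\ell_g}H^i\big(X,\ \Lambda^{\ell_1}T_X\otimes\dots\otimes\Lambda^{\ell_g}T_X\big),$$

where each summand has parity $i+\ell_1+\dots+\ell_g$.

*Proof.* By Proposition 3.6, the composite is the image under $\rho$ of $\pi_*(\Delta^*\Delta_*)^g\mathcal O_X$. By the projection formula this is $R\Gamma\big(X,(\Delta^*\Delta_*\mathcal O_X)^{\otimes g}\big)$. The analytic Hochschild–Kostant–Rosenberg theorem [BF] states that

$$\Delta^*\Delta_*\mathcal O_X\cong\bigoplus_\ell\Omega_X^\ell[\ell].$$

The form $\omega$ identifies $\Omega^\ell_X$ with $\Lambda^\ell T_X$. Finally, $\rho$ retains only the parity of the degree. ∎

This proves part (3) of the main theorem. These are the state spaces predicted in [RW]. For the non-compact target $T^*\mathbb C^n$ with polynomial functions, the same expression reproduces the spaces found in [BCR].

The partition function of $\Sigma_g\times S^1$, framed so as to compute the trace of the identity, is the superdimension of $\mathcal Z_X(\Sigma_g)$. By Riemann–Roch it equals $\chi(\mathcal O_X)$ for $g=0$, the topological Euler number of $X$ for $g=1$, and $0$ for $g\geq2$.

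**Example 3.9.** Every K3 surface, algebraic or not, defines a fully extended framed 3-dimensional TQFT. Its state spaces on $S^2$ and $T^2$ are purely even, of dimensions 2 and 24.

## A Two technical lemmas

The first lemma says that finite covers are respected by every functor compatible with the local colimits.

**Lemma A.1.** Let $\mathcal K$ be a 2-category whose Hom categories have finite colimits, preserved by composition. Let $e_i$ be finitely many commuting idempotent comonads on $x\in\mathcal K$. Suppose that their products $e_I$ have images $x_I$ and satisfy $\operatorname{colim}_Ie_I=1_x$.

Let $F$ be a 2-functor from $\mathcal K$ or $\mathcal K^{\mathrm{op}}$ to categories with finite colimits, which preserves finite colimits in Hom categories. Then $F(x)=\lim_IF(x_I)$.

Consequently, a natural transformation between such functors that is invertible at every $x_I$ is invertible at $x$. The dual statements hold for monads and finite limits.

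*Proof.* The category $F(x_I)$ is the coreflective subcategory of $F(x)$ cut out by $e_I$. The restriction functor $F(x)\to\lim_IF(x_I)$ has the left adjoint $(m_I)\mapsto\operatorname{colim}_Im_I$. The counit is invertible by assumption. The unit is invertible because

$$e_J\operatorname{colim}_Im_I=\operatorname{colim}_Im_{I\cup J}=m_J .$$

For monads, reverse the 2-morphisms. ∎

By the Yoneda lemma, the same conclusions hold for functors with values in any 2-category of this kind.

The second lemma computes the obstruction groups.

**Lemma A.2.** If $E$ is a finite-dimensional holomorphic representation of $\mathrm{GSp}(2n)$ of weight $w$, then $H^i(\mathcal D,E)=0$ for $i>-w$. Moreover,

$$H^3(\mathcal D,\mathbb Z/2)=0\qquad\text{and}\qquad H^4(\mathcal D,\mathcal O^\times)=0 .$$

*Proof. Reduction to a classifying stack.* Let $G$ be the following sheaf of groups on complex manifolds. Its $S$-points are germs along $S\times\{0\}$ of families of conformally symplectic maps of $\mathbb C^{2n}$ that fix $0$. Let $\mathcal D_0$ be the category of germs of objects $(S,N)\in\mathcal D$ along a section $S\to N$. This is the category of trivial $G$-torsors over domains.

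Define $v\colon\mathcal D\to\mathcal D_0$ by sending $(B,U)$ to the germ of $U\times_BU\to U$ along the diagonal. A map from the germ of $(S,N)$ to $v(B,U)$ is the same as a germ of maps $(S,N')\to(B,U)$, where $N'$ is a neighbourhood of the section. So the comma categories under objects of $\mathcal D_0$ are cofiltered, and $v$ is cofinal.

For each sheaf $F$ in the statement, $R\Gamma(\mathcal D,F)=\lim_{(B,U)}R\Gamma(U,F)$. This diagram is pulled back along $v$. Hence $H^*(\mathcal D,F)=H^*(\mathbf BG,F)$, the cohomology of the classifying stack.

*Constant coefficients.* Write $G=\mathrm{GSp}(2n)\ltimes G_1$, where $G_1$ consists of the germs tangent to the identity. Generating functions $q\cdot p'+h(q,p')$ identify $G_1$, as a sheaf of sets, with the germs $h$ vanishing to order three. Conjugation by a scalar $t$ acts by

$$(t\cdot h)(z)=t^{-2}h(tz).$$

This action extends to $t=0$ and contracts $G_1$. So for constant coefficients, $\mathbf BG$ has the cohomology of the classifying space of $\mathrm{GSp}(2n)$. That space is fibred over $B\mathbb C^\times$ with fibre $B\mathrm{Sp}(2n)$. Its integral cohomology is therefore free and concentrated in even degrees.

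This gives $H^3(\mathbf BG,\mathbb Z/2)=0$ and $H^5(\mathbf BG,\mathbb Z)=0$. By the exponential sequence, the claim about $\mathcal O^\times$ follows from the first assertion for the trivial representation.

*Vector bundle coefficients.* Use the spectral sequence

$$E_1^{m,j}=H^j\big([G_1^m/\mathrm{GSp}(2n)],E\big)\Rightarrow H^{m+j}(\mathbf BG,E).$$

Averaging over a compact form of $\mathrm{GSp}(2n)$ embeds $E_1^{m,j}$ into $H^j(G_1^m,\mathcal O)\otimes E$. The image consists of classes $\xi$ that are homogeneous of degree $d=-w$ for the scalar action.

Such a class equals the Taylor coefficient of $t^d$ in its pull-back along the action map $\mathbb C\times G_1^m\to G_1^m$. Taylor coefficients make sense in cohomology because $\mathbb C$ is Stein. In particular $\xi=0$ if $d<0$.

Let $d\geq0$, and let $h'$ be the Taylor polynomial of $h$ of degree $d+2$. Then

$$t\cdot h=t\cdot h'+t^{d+1}\tilde h_t ,$$

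where $\tilde h_t$ is holomorphic in $t\in\mathbb C$. Pull $\xi$ back along the map $(t,\tau,h)\mapsto t\cdot h'+\tau\tilde h_t$, applied in each factor. The coefficient of $t^d$ is the same after setting $\tau=t^{d+1}$ as after setting $\tau=0$.

Hence $\xi$ is pulled back from the finite-dimensional vector space of $m$-tuples of polynomials $h'$. So $\xi=0$ for $j>0$. For $j=0$, it is a polynomial of weighted degree $d$ in the Taylor coefficients of its arguments.

The row $j=0$ is computed by normalised cochains, which vanish whenever one of their $m$ arguments is $h=0$. Every Taylor coefficient has degree at least 1. So a non-zero normalised cochain has $m\leq d$, which proves the lemma. ∎
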